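# REDUCIBLE DOUBLE LOCI AND DEGENERATE SECANT VARIETIES

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of Franchetta, the projected Veronese surface is the only smooth surface in $\mathbf P^4$ whose general projection to $\mathbf P^3$ has a reducible double curve. For a smooth $n$-fold in $\mathbf P^N$, Lopez and Ran showed that the double locus is irreducible if $3n>2(N-1)$. We settle the borderline case $3n=2(N-1)$: the double locus is reducible precisely for the projections of the four Severi varieties. We also prove that, in codimension $2\le c\le n$, the double locus has at most $\binom{2c-1}{c}$ components, and that only projected quadratic Veronese varieties reach this number. The same bound holds for the degree of a secant variety of dimension $n+c$. Hence, in each dimension, the degenerate secant varieties of smooth varieties form a bounded family.

## 0. Introduction.

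Project the Veronese surface isomorphically to $\mathbf P^4$, and then from a general point to $\mathbf P^3$. The result is Steiner's quartic, whose double curve consists of three lines. Franchetta [Fr] proved that no other smooth surface in $\mathbf P^4$ gives a reducible double curve.

There are three lines because the secant variety of the Veronese surface is a cubic. The other Severi varieties, namely $\mathbf P^2\times\mathbf P^2\subset\mathbf P^8$, $\mathbf G(1,5)\subset\mathbf P^{14}$ and the $E_6$-variety in $\mathbf P^{26}$, share this property. Their isomorphic projections are therefore smooth $n$-folds in $\mathbf P^N$, with $3n=2(N-1)$, whose double locus has three components. Lopez and Ran [LR] proved irreducibility for $3n>2(N-1)$ and pointed out that these examples make their result sharp. This leaves the problem of extending Franchetta's classification: are there any other examples with $3n=2(N-1)$? To our knowledge this was open for $n>2$. We show that there are none (theorem (2.1)). Since no assumption on linear normality is made, this also strengthens Zak's characterization [Z] of the Severi varieties.

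Gruson and Peskine [GP] conjecture more generally that the $k$-fold locus is irreducible if $(k+1)(N-n-1)<N-1$. Our result describes the boundary of this range for $k=2$. We do not treat $k\geq3$.

In higher codimension one may ask how many components the double locus can have. This is essentially a question about the degree of the secant variety $SX$ of a smooth $n$-fold $X$ with $\dim SX\le 2n$. Secant defective varieties have been classified for $n\le4$ (see [CCR] and the references there). In general one has Zak's bound on their embedding dimension [Z], and the lower bounds of [CR] for $\deg SX$, but we know of no earlier upper bound in terms of $n$. The degree of $X$ itself is unbounded. We prove that $\deg SX\le\binom{2c-1}{c}$, where $\dim SX=n+c$, and we determine when equality holds (theorems (3.1) and (4.1)). It follows that $X$ lies on a variety of bounded degree with the same secant variety (corollary (3.4)).

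Both results come from the finite cover $\Sigma$ of $SX$ whose points are the connected components of the entry loci. We introduce it in §1. In §2 we follow Lopez and Ran in looking at its ramification divisor. We then use the classical theory of foci (see [FP]) to show that the entry loci over this divisor are quadrics, and that they deform. Russo's classification [R] finishes the proof. In §3 we bound the Hilbert function of $\Sigma$ by interpolation on tangent spaces, and in §4 we refine the count to treat the case of equality.

## 1. The Stein factorization of the secant map.

We work over $\mathbf C$. Let $X\subset\mathbf P^N$ be a smooth irreducible variety of dimension $n$, with hyperplane class $H$, canonical class $K$ and embedded tangent spaces $T_x$. We write

$$\dim SX=n+c,\qquad \delta=n+1-c,$$

and we assume throughout that $2\le c\le n$, so that $\delta\geq1$.

A point of the blow-up of $X\times X$ along the diagonal determines a secant or tangent line. Let $I$ be the corresponding $\mathbf P^1$-bundle. It is smooth of dimension $2n+1$. We write its points as $(x,y,p)$, where $p$ lies on the line, and we let $E\subset I$ be the irreducible divisor $x=y$. We have the maps

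$$p_1,p_2:I\to X,\qquad f:I\to SX$$

sending $(x,y,p)$ to $x$, $y$ and $p$. A subscript $i=1,2$ on a divisor class denotes pull-back by $p_i$. Exchanging $x$ and $y$ gives an involution $\iota$ of $I$ which fixes $E$ pointwise. Let

$$I\xrightarrow{\ h\ }\Sigma\xrightarrow{\ g\ }SX$$

be the Stein factorization of $f$. The variety $\Sigma$ is normal and $L=g^*\mathcal O(1)$ is ample. We set

$$s(X)=L^{n+c}=\deg g\cdot\deg SX .$$

The pair $(\Sigma,L)$ does not change under isomorphic projections of $X$. If $SX=\mathbf P^N$, the general fibre $f^{-1}(p)$ is smooth with $s(X)$ components. By the trisecant lemma, $p_1$ maps it birationally onto the double locus of the projection from $p$ (cf. [LR]). Thus in all cases $s(X)$ is the number of components of the double locus of a general projection $X\to\mathbf P^{n+c-1}$.

**Lemma 1.1** *Let $p\in SX\setminus X$. Then:*

*(i) $p_1$ is finite on $f^{-1}(p)$;*

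*(ii) on $f^{-1}(p)$ one has $H_1=H_2=E$ and $K_I=K_1+K_2+nH_1$.*

*Moreover:*

*(iii) $h(E)=\Sigma$ and $h\circ\iota=h$.*

*Proof.* A line through $p$ meets $X$ in a finite set, which gives (i). The Plücker class of the family of secant lines is $H_1+H_2-E$. Hence

$$K_I=K_1+K_2+(n-1)E+(H_1+H_2-E)-2f^*H .$$

On $f^{-1}(p)$ each line is spanned by $x$ and $p$, and also by $y$ and $p$. So there the Plücker class equals both $H_1$ and $H_2$, and (ii) follows. In particular $E$ is ample on the general fibre of $h$, which has positive dimension. This fibre therefore meets $E$. Since $\iota$ commutes with $f$ and fixes $E$, it preserves the fibre. ⋄

## 2. The case $3n=2(N-1)$.

The goal of this section is the following result.

**Theorem 2.1** *Let $X\subset\mathbf P^N$ be a smooth, irreducible, non-degenerate variety of dimension $n\le N-2$, with $3n\geq2(N-1)$. The double locus of the projection of $X$ from a general point is reducible if and only if $X$ is an isomorphic projection of a Severi variety. It then has three components.*

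Zak's theorem on linear normality [Z] gives $SX=\mathbf P^N$. For a projected Severi variety, $\Sigma$ is the secant cubic and $s(X)=3$. Conversely, assume $\deg g\geq2$. By [LR] we have $3n=2(N-1)$, that is

$$n=2\delta,\qquad N=3\delta+1 .$$

The case $\delta=1$ is Franchetta's theorem, so we assume $\delta\geq2$.

Since $\mathbf P^N$ is simply connected, purity of the branch locus provides a prime divisor $R\subset\Sigma$ along which $g$ ramifies. Let $B=g(R)$. Choose a general line $\lambda\subset\mathbf P^N$ and a point $\sigma\in R\cap g^{-1}(\lambda)$. Then $\sigma$ is a general point of $R$, and $b=g(\sigma)$ is not on $X$.

By Bertini's theorem, $J=f^{-1}(\lambda)$ is smooth and irreducible of dimension $\delta+1$. It is fibred by $h$ over the smooth curve $g^{-1}(\lambda)$. We write the fibre over $\sigma$ as $\sum m_iF_i$ and we put

$$F=\sum F_i,\qquad Q=p_1(F)=p_2(F).$$

The reduced scheme $Q$ has pure dimension $\delta$. Finally, let $\eta$ be the tangent hyperplane to $B$ at $b$, and let $\Lambda$ be the closure of the fibre through $b$ of the Gauss map of $B$. By biduality, $\Lambda$ is a linear space. The tangent space $U$ to the dual variety $B^*$ at $\eta$ is the space of linear forms vanishing on $\Lambda$, modulo the equation of $\eta$.

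**Lemma 2.2** *One has:*

*(i) $\eta$ is tangent to $X$ along $Q$, and $b\notin T_x$ for $x$ general in any component of $Q$;*

*(ii) $\dim\Lambda=\delta+1$, and $Q$ is a hypersurface in $\Lambda$ of some degree $e\geq2$;*

*(iii) $F$, polarized by $H_1$, is a complete intersection of type $(e,e-1)$ in $\mathbf P^{\delta+2}$.*

*Proof.* (i) The divisor $E$ is irreducible and dominates $\mathbf P^N$. So its fibre over the general point $b$ of the hypersurface $B$ has dimension at most $2n-N=\delta-1$. This proves the second assertion and shows that no $F_i$ lies in $E$.

Since $g$ ramifies along $R$, the image of $dg_\sigma$ is the tangent space to $B$. By Terracini's lemma, the image of $df$ at a point $(x,y,b)$ with $x\neq y$ corresponds to $\langle T_x,T_y\rangle$. Hence $T_x\subset\eta$ for all $x\in Q$.

(ii) As $\sigma$ moves in a small Zariski open subset of $R$, the pairs $(\eta,x)$ with $x\in Q$ sweep out a set whose closure we call $\mathcal Q\subset B^*\times X$. All its components dominate $B^*$. On $\mathcal Q$ we have $\eta(x)=0$ and, by (i), $\eta(dx)=0$. Therefore $d\eta(x)=0$, so that $U$ vanishes on $Q$. This means $Q\subset\Lambda$.

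By Zak's theorem on tangencies [Z], the locus where $\eta$ is tangent to $X$ has dimension at most $N-n-1=\delta$. So $Q$ is a union of components of this locus, and for fixed $\eta$ there are only finitely many possibilities for $Q$. As $\sigma$ is general, $Q$ does not change when $\sigma$ moves slightly on $R$ with $b'=g(\sigma)$ staying in $\Lambda$.

Fix $x\in Q$ with $b\notin T_x$. For all $b'\in\Lambda$ near $b$, the line $\langle x,b'\rangle$ then contains a second point of $Q$. Hence $\Lambda$ lies in the cone over $Q$ with vertex $x$, and $\dim\Lambda\le\delta+1$. Since $b\in\Lambda\setminus Q$, assertion (ii) follows.

(iii) Let $q(z)=0$ be the equation of $Q$ in $\Lambda$. Define $F'\subset\mathbf P^{\delta+2}$ by

$$q(z)=0,\qquad \frac{q(z+tb)-q(z)}{t}=0 .$$

Since $q(b)\neq0$, this scheme is finite over the $\mathbf P^\delta$ of lines through $b$ in $\Lambda$. Its general fibre consists of $e(e-1)$ reduced points. So $F'$ is a reduced, connected complete intersection. The map $(z,t)\mapsto([z],[z+tb],b)$ embeds it in $f^{-1}(b)$, and the image contains $F$. But $F$ is a connected component of $f^{-1}(b)$, so $F=F'$. ⋄

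In particular $\dim B^*=2\delta-1$, and $\mathcal Q$ has pure dimension $3\delta-1$.

**Proposition 2.3** *One has $e=2$.*

*Proof.* Near $\eta$, the conormal variety of $B$ is a projective bundle over $B^*$ with fibre $\Lambda$. It contains $\mathcal Q$ and maps birationally to $B$. Along $\Lambda$, the differential of this map induces

$$A:U\otimes\mathcal O_\Lambda\longrightarrow N_{\Lambda/\eta}=\mathcal O_\Lambda(1)^{2\delta-1}.$$

This is a square matrix of linear forms, invertible at $b$. The fibres of $\mathcal Q\to X$ have dimension at least $\delta-1$, so $A$ has corank at least $\delta-1$ along $Q$. Thus $q^{\delta-1}$ divides $\det A$, and

$$e(\delta-1)\le2\delta-1 .$$

It remains to exclude the case $\delta=2$, $e=3$, which we now assume.

Being a complete intersection in $\mathbf P^N$, the surface $Q$ is regularly embedded in $X$. Let $\mathcal N$ be its normal bundle in $X$. By (2.2, i) the equation of $\eta$ is a section of $\mathcal I_{Q/X}^2(1)$. It therefore defines a symmetric map

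$$\theta:\mathcal N\to\mathcal N^*(1),$$

its Hessian. Restricting linear forms to $X$ gives a second map

$$\beta:U\otimes\mathcal O_Q\to\mathcal N^*(1).$$

Let $x$ be general in a component of $Q$. By (2.2, i), $\Lambda\cap T_x$ is the tangent plane to $Q$, so $\beta_x$ is surjective. Differentiate the condition $T_x\subset\eta$ along a tangent vector $(u,w)$ to $\mathcal Q$ at $(\eta,x)$. We obtain

$$\beta_x(u)+\theta_x(w)=0. \tag{1}$$

Every $u\in U$ occurs here, by generic smoothness. Hence $\theta_x$ is an isomorphism.

By adjunction $\det\mathcal N=-H-K$. So $\det\theta$ is a section of $D=2H-2\det\mathcal N=4H+2K$, and it vanishes on no component of $Q$. On the other hand $\omega_F$ is trivial by (2.2, iii). Adjunction on $J$ and (1.1, ii) give $F|_F=-(K_1+K_2+4H_1)$, that is, $D_1+D_2=-2F|_F$. Since $\sum m_iF_i$ is a fibre,

$$\sum m_i\,(D_1+D_2)\cdot H_1\cdot F_i=0 .$$

The maps $F\to Q$ are finite and surjective, and $H_1$ is ample on $F$. We conclude that $\det\theta$ has no zeros.

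A surface in $\mathbf P^3$ is simply connected, so $\operatorname{Pic}(Q)$ has no torsion. Thus $\det\mathcal N^*(1)\simeq\mathcal O_Q(1)$. The $2\times2$ minors of $\beta$ then form a non-zero vector $\kappa$ of linear forms on $\Lambda$, and $\kappa(x)$ spans $\ker\beta_x$ for $x$ as above.

Now choose a non-zero vector $(u,0)$ tangent to the fibre of $\mathcal Q\to X$ at $(\eta,x)$. Then $A_xu=0$, and $\beta_x(u)=0$ by (1). It follows that $A\kappa$ vanishes on $Q$. Its entries are quadrics and $Q$ is a reduced cubic, so $A\kappa=0$ identically. This contradicts the invertibility of $A$. ⋄

**Proposition 2.4** *The general fibre of $h$ is mapped by $p_1$ onto a quadric of dimension $\delta$.*

*Proof.* By (2.2, iii) and (2.3), $F\simeq Q$ is a reduced quadric. If it is reducible, its two components are exchanged by $\iota$. In either case the fibre of $J$ over $\sigma$ is $mF$ for some $m$.

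Let $t$ be a coordinate on a small disc around $\sigma$ in $g^{-1}(\lambda)$. The preimage of the disc retracts onto $F$, so it is simply connected. Hence $t\circ h$ has an $m$-th root on it. This root is constant on the fibres, which are compact and connected. It is therefore a function of $t$, and $m=1$.

By flatness and semicontinuity, the general fibre has $H_1^\delta=2$ and $h^0(H_1)\le\delta+2$. Its image is thus a quadric or a linear space. If $(x,y,p)$ is a general point of the fibre, the image contains $x$ and $y$ but not $p$. So it is not linear. ⋄

*Proof of theorem (2.1).* Proposition (2.4) says that $X$ is a *local quadratic entry locus* variety of type $\delta=n/2$, in the sense of [R]. By [R, corollary 3.2], such a variety with $\delta\geq2$ is one of the following:

(a) a Severi variety or an isomorphic projection of one;

(b) $\mathbf P^1\times\mathbf P^3\subset\mathbf P^7$, or a codimension two linear section of $\mathbf G(1,4)\subset\mathbf P^9$ or of the spinor variety $S^{10}\subset\mathbf P^{15}$;

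(c) a linearly normal Fano $16$-fold in $\mathbf P^{25}$, of Picard number one, whose lines through a general point form the variety $S^{10}\subset\mathbf P^{15}$.

Mok [M] proved that a Fano manifold of Picard number one with this variety of minimal rational tangents is the $E_6$-variety. That variety is not linearly normal in $\mathbf P^{25}$, so (c) does not occur.

For the three homogeneous varieties in (b), the entry locus of every external point is a quadric. The general entry locus of $X$ is then a positive-dimensional linear section of a quadric, so that $\deg g=1$. Only (a) remains. ⋄

## 3. Tangent spaces meeting in pairs.

We return to the general setting of §1.

**Theorem 3.1** *Let $X$ be a smooth irreducible $n$-fold with $\dim SX=n+c$, where $2\le c\le n$. Then*

$$\deg SX\le s(X)\le\binom{2c-1}{c}.$$

We first reduce to the case $c=n$. Suppose $c<n$, and let $X'$ be the section of $X$ by a general hyperplane $\Pi$. For general $p\in SX\cap\Pi$, the fibre over $p$ of the secant map of $X'$ is the locus $x\in\Pi$ in $f^{-1}(p)$. By (1.1, i) this locus meets every component of $f^{-1}(p)$. Hence $SX'=SX\cap\Pi$, the number $c$ is unchanged, and $s(X')\geq s(X)$.

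So let $c=n$. Consider the $\mathbf P^n$-bundle

$$P=\{(x,q):x\in X,\ q\in T_x\}.$$

It is birational to $E$. Since $P$ is normal and $g$ is finite, $h|_E$ induces a morphism $\pi:P\to\Sigma$ with $g\pi(x,q)=q$. By (1.1, iii), $\pi$ is surjective, hence generically finite. By Terracini's lemma, two general tangent spaces $T_x$, $T_y$ meet in a single point $\psi(x,y)$. We need to know that they also meet on $\Sigma$.

**Lemma 3.2** *One has:*

*(i) $\pi(x,\psi(x,y))=\pi(y,\psi(x,y))$ for general $x,y$;*

*(ii) the rational map $(x,y)\mapsto(x,\psi(x,y))$ dominates $P$;*

*(iii) if $x$ is general and $y$ tends to $x$ along an arc with general tangent direction, then $\psi(x,y)$ tends to $x$.*

*Proof.* Write $X$ locally as a graph $a\mapsto(a,\varphi(a))$, with $a\in\mathbf C^n$, and let $\mathrm{II}_a$ be the Hessian of $\varphi$. Since $g\pi$ is generically finite, $\mathrm{II}_a(w,\cdot)$ is injective for general $a,w$.

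We use local coordinates $(a,s,t,w)$ on $I$, with $w=(1,w_2,\dots,w_n)$, in which $x$, $y$ and $p$ lie over $a+sw$, $a-tw$ and $a$. Linear interpolation gives

$$p=(a,\ \varphi(a)+st\,\gamma),$$

where $\gamma$ is holomorphic and equals $\frac12\mathrm{II}_a(w,w)$ for $s=t=0$. We work near a general point with $s=t=0$. After a linear change of the components of $\varphi$, the function $\gamma_1$ is a unit and

$$a,\qquad s'=s\gamma_1,\qquad t,\qquad w'=(\gamma_2/\gamma_1,\dots,\gamma_n/\gamma_1)$$

are again coordinates. The first $2n$ coordinates of $p$ are $(a,\ s't,\ s't\,w')$, up to adding functions of $a$. They are generically finite on $\Sigma$, and their general level sets in a polydisc are connected. Hence $h$ depends only on $a$, $w'$ and $s't$.

The divisor $E$ is given by $s=-t$. On it we have $s't=\tau^2$, where $\tau=t\sqrt{-\gamma_1}$, and $(a,\tau,w')$ are coordinates. So $(a,\tau,w')$ and $(a,-\tau,w')$ give points $(x,q)$ and $(y,q)$ of $P$ with the same image in $\Sigma$. Here $x$ and $y$ lie over $a\mp tw+O(t^2)$. The pairs $(x,y)$ therefore fill an open subset of $X\times X$, and the pairs $(x,q)$ fill an open subset of $P$. This proves (i) and (ii).

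For (iii), take $x=0$ and $\varphi=O(|a|^2)$. Let $y$ lie over $a=\varepsilon w+O(\varepsilon^2)$. The map $d\varphi_a=\varepsilon\,\mathrm{II}_0(w,\cdot)+O(\varepsilon^2)$ is injective, so $T_x$ and $T_y$ do not meet at infinity. Their common point $(v,0)$ satisfies $d\varphi_a(v)=d\varphi_a(a)-\varphi(a)=O(\varepsilon^2)$. Thus $v=O(\varepsilon)$. ⋄

Let $\Omega\subset X\times X$ be a symmetric dense open set on which $T_x\cap T_y$ is one point, different from $x$ and $y$, and (3.2, i) holds. We also require that $\pi(x,\psi(x,y))$ be a smooth point of $\Sigma$, at which $g$ is an immersion and over which $\pi$ is finite and étale.

Let $X^\circ\subset X$ be a dense open set of points $x$ such that $(x,y)\in\Omega$ for general $y$, the map $\psi(x,\cdot)$ dominates $T_x$, and (3.2, iii) holds. The Gauss map of $X$ is birational [Z], so we may assume it injective on $X^\circ$.

Set $V_k=H^0(\Sigma,L^k)$. An element $G\in V_k$ restricts, via $\pi$, to a form $G_x$ of degree $k$ on each $T_x$. We write $\operatorname{ord}_xG$ for the order of $\pi^*G$ along the fibre of $P$ over $x$. The definition of $\Omega$ gives

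$$(x,y)\in\Omega,\quad\operatorname{ord}_xG\geq a\quad\Longrightarrow\quad\operatorname{mult}_{\psi(x,y)}G_y\geq a. \tag{2}$$

We put

$$M=\binom{n+k}{n},\qquad\mu(a)=\binom{n+a-1}{n},\qquad\Phi(m)=\binom{M-m+1}{2}.$$

**Proposition 3.3** *Let $x_1,\dots,x_r$ be distinct points of $X^\circ$, where $r\geq0$. Let $a_1,\dots,a_r$ be non-negative integers with $\sum a_i\le k$, and set $m=\sum\mu(a_i)$. Then*

$$\dim\{G\in V_k:\operatorname{ord}_{x_i}G\geq a_i\text{ for all }i\}\le\Phi(m).$$

*Proof.* The maps $\psi(x_i,\cdot)$ dominate distinct linear spaces, so the points $\psi(x_i,y)$ are distinct for general $y$. Since $\sum a_i\le k$, the forms of degree $k$ on $T_y$ with multiplicity at least $a_i$ at these points make up a space $W_y$ of dimension $M-m$. By (2), $G_y\in W_y$ for every $G$ under consideration.

Choose general points $y_1,\dots,y_{M-m}$ of $X$. If $G_{y_i}=0$ for all $i<j$, then $G_{y_j}$ vanishes at the points $\psi(y_i,y_j)$. These are $j-1$ general points of $T_{y_j}$. So $G_{y_j}$ lies in a subspace of $W_{y_j}$ of dimension $M-m-j+1$.

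If all the $G_{y_i}$ are zero, the same argument gives $G_y=0$ for general $y$, and hence $G=0$. The required dimension is thus at most $1+2+\dots+(M-m)=\Phi(m)$. ⋄

*Proof of theorem (3.1).* We may assume $c=n$. Taking $r=0$ in (3.3), we get

$$\dim V_k\le\Phi(0)=\frac{k^{2n}}{2\,(n!)^2}+O(k^{2n-1}).$$

Therefore $L^{2n}\le\frac12\binom{2n}{n}=\binom{2n-1}{n}$. ⋄

**Corollary 3.4** *With $X$ as in (3.1), set $d=\binom{2c-1}{c}$. There is an irreducible variety $W\supset X$ with $SW=SX$ and $\deg W\le d^{\,c+1}$. For fixed $n$, the varieties $SX$ and $W$, taken in their linear spans, belong to bounded families.*

*Proof.* By (3.1), $SX$ is the common zero set of some forms $\Psi$ of degree at most $d$. By Zorn's lemma there is a maximal set $Z\supset X$ such that $\Psi(sz+tz')=0$ for all these forms, all $z,z'\in Z$ and all $s,t$.

By maximality, $Z$ consists of all the points $z$ which satisfy these equations for every $z'\in Z$. So $Z$ is cut out on $SX$ by forms of degree at most $d$. Let $W$ be a component of $Z$ containing $X$. Then $SW=SX$, and $W$ has codimension at most $c$ in $SX$. Bézout's theorem gives the degree bound. Finally, the span of $SX$ has dimension less than $2n+d$. ⋄

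**Remarks 3.5** (i) One cannot take $W=X$. Smooth hypersurface sections of $\mathbf G(1,5)$ have arbitrarily large degree, and their secant varieties lie in the Pfaffian cubic.

(ii) Smoothness cannot be dropped from (3.1), as cones over curves of large degree show.

(iii) For $c=n$ and $k=1$, the inequality $\dim V_k\le\Phi(0)$ gives back Zak's bound $N\le n(n+3)/2$ for non-degenerate $X$.

## 4. The case of equality.

We now determine the varieties for which the bound is attained.

**Theorem 4.1** *In theorem (3.1) one has $s(X)=\binom{2c-1}{c}$ if and only if $c=n$ and $X$ is the quadratic Veronese variety $v_2(\mathbf P^n)$ or an isomorphic projection of it.*

Until the final proof we assume $c=n\geq2$ and $s(X)=\binom{2n-1}{n}$. This means

$$\dim V_k=\Phi(0)+O(k^{2n-1}). \tag{3}$$

Let $t_x$ be the Zariski tangent space to $X$ at $x$. If $\operatorname{ord}_xG\geq j$, the $j$-th Taylor coefficient of $G$ at $x$ is an element

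$$\partial_x^jG\in S^jt_x^*\otimes H^0(T_x,\mathcal O(k)).$$

It is zero exactly when $\operatorname{ord}_xG>j$. The first factor has dimension $\nu(j)=\mu(j+1)-\mu(j)$.

**Lemma 4.2** *Let $x\in X^\circ$ and $\operatorname{ord}_xG\geq j$. For every $w\in t_x$, the form $\partial_x^jG(w)$ has multiplicity at least $j$ at $x$. If moreover $(x',x)\in\Omega$ and $\operatorname{ord}_{x'}G\geq a$, it has multiplicity at least $a$ at $\psi(x',x)$.*

*Proof.* It suffices to treat general $w$. Take an arc $y(\varepsilon)$ through $x$ with tangent $w$, such that $(x,y(\varepsilon))\in\Omega$ for $\varepsilon\neq0$. Then $\partial_x^jG(w)$ is the limit of the forms $\varepsilon^{-j}G_{y(\varepsilon)}$. By (2), these have multiplicity at least $j$ at $\psi(x,y(\varepsilon))$ and at least $a$ at $\psi(x',y(\varepsilon))$. The first point tends to $x$ by (3.2, iii), and the second tends to $\psi(x',x)$. ⋄

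We shall also use the identity $\nu(M-m)=\Phi(m)-\Phi(m+\nu)+\binom\nu2$. For $a\le k$ and $m+\mu(a)\le M$, it sums to

$$\sum_{j<a}\nu(j)\bigl(M-m-\mu(j)\bigr)=\Phi(m)-\Phi(m+\mu(a))+O(k^{2n-1}). \tag{4}$$

**Lemma 4.3** *One has $\deg\pi\le2$.*

*Proof.* Suppose not. Take a general pair $(x_1,x_2)$ and put $q=\psi(x_1,x_2)$. By (3.2), $\sigma=\pi(x_1,q)=\pi(x_2,q)$ is a general point of $\Sigma$. So it has a third preimage $(x_3,q)$, with $x_3\in X^\circ$.

Let $a=\lfloor k/3\rfloor$ and $a'=\lfloor a/3\rfloor$. We filter $V_k$ by raising first $\operatorname{ord}_{x_1}$ to $a$, then $\operatorname{ord}_{x_2}$ to $a$, and then $\operatorname{ord}_{x_3}$ to $a'$. Lemma (4.2) bounds the graded pieces in the first two stages.

For the third stage, note that the fibres of $P$ over $x_1$ and $x_2$ map to smooth $n$-folds of $\Sigma$. These meet transversally at $\sigma$, because $g$ is an immersion there and $T_{x_1}\cap T_{x_2}=\{q\}$. A section vanishing to order $a$ along both has multiplicity at least $2a$ at $\sigma$. Hence the forms $\partial_{x_3}^jG(w)$ have multiplicity at least $2a-j$ at $q$.

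Applying (3.3) to the last term of the filtration, we find

$$\begin{aligned}\dim V_k\le{}&\sum_{j<a}\nu(j)\bigl(M-\mu(j)\bigr)+\sum_{j<a}\nu(j)\bigl(M-\mu(a)-\mu(j)\bigr)\\&+\sum_{j<a'}\nu(j)\bigl(M-\mu(2a-j)\bigr)+\Phi\bigl(2\mu(a)+\mu(a')\bigr).\end{aligned}$$

By (4) the right hand side equals

$$\Phi(0)-\sum_{j<a'}\nu(j)\bigl[\mu(2a-j)-2\mu(a)-\mu(j)\bigr]+O(k^{2n-1}).$$

For $n\geq2$ and $j\le a/3$ one has $(2a-j)^n-2a^n-j^n\geq\frac23a^n$. So for large $k$ the sum is at least a positive constant times $k^{2n}$. This contradicts (3). ⋄

**Lemma 4.4** *No line contained in $X$ meets $X^\circ$.*

*Proof.* Let $\ell\subset X$ be a line through $x\in X^\circ$, and take $q\in\ell\setminus\{x\}$. The curve $C=\ell\times\{q\}$ lies in $P$, and $\pi$ contracts it to a point $\sigma$.

The order along $C$ and the order at the point $(x,q)$ induce two divisorial valuations of $\mathbf C(\Sigma)$ centred at $\sigma$. By the theorem of Izumi and Rees (see [HS]), any two divisorial valuations centred at the same closed point of a normal variety are linearly comparable on its local ring. So there is a constant $0<\epsilon\le1$, independent of $k$, such that $\operatorname{ord}_xG\geq j$ forces $\pi^*G$ to vanish to order at least $\epsilon j$ along $C$.

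Blow up the fibre of $P$ over $x$. The exceptional divisor is $\mathbf P(t_x)\times T_x$, and the strict transform of $C$ meets it at $z=([\ell],q)$. We conclude that $\partial_x^jG$, seen as a section of $\mathcal O(j,k)$ on this divisor, has multiplicity at least $\epsilon j$ at $z$.

By (4.2), $\partial^j_xG$ lies in $S^jt_x^*\otimes H^0(T_x,\mathfrak m_x^j(k))$. For $2j\le k$ this space generates $j$-jets at $z$. The multiplicity at $z$ therefore imposes at least $(\epsilon j)^{2n-1}/(2n-1)!$ conditions on it. Taking $a=\lfloor k/2\rfloor$ and using (3.3) and (4), we obtain

$$\dim V_k\le\Phi(0)-\sum_{j<a}\frac{(\epsilon j)^{2n-1}}{(2n-1)!}+O(k^{2n-1}).$$

This again contradicts (3). ⋄

*Proof of theorem (4.1).* The secant variety of $v_2(\mathbf P^n)$ is the image of $\mathbf P^n\times\mathbf P^n$ under the two-to-one map given by the symmetric bilinear forms. It has dimension $2n$ and degree $\frac12\binom{2n}{n}$. So equality holds for $v_2(\mathbf P^n)$ and its isomorphic projections.

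Conversely, assume equality, and first let $c=n$. The general fibre $F$ of $h$ is a curve, and by (1.1, ii) and (4.3),

$$H_1\cdot F=E\cdot F=\deg\pi\le2 .$$

(For the relation between tangent degree two and conics, see also [HR].) The curve $p_1(F)=p_2(F)$ joins two general points of $X$. By (4.4) it is a smooth conic, and as it passes through two general points, its anticanonical degree is at least $n+1$.

Again by (4.4), the conics through a general point $x$ do not degenerate. They cover $X$, so $X$ has Picard number one [K, IV.3.13.3]. Every curve through $x$ has degree at least two, and hence anticanonical degree at least $n+1$. By [CMS, corollary 0.4], a uniruled $n$-fold with this property at a general point is $\mathbf P^n$. Since $X$ contains conics but no line through $x$, we have $H=\mathcal O(2)$.

Finally let $c<n$. By the reduction in §3, equality also holds for a general $c$-dimensional linear section of $X$. Then $(\mathbf P^c,\mathcal O(2))$ is a hyperplane section of a smooth $(c+1)$-fold $X'$. By Lefschetz's theorem, $\operatorname{Pic}(X')\to\operatorname{Pic}(\mathbf P^c)$ is injective with torsion free cokernel, hence bijective. Adjunction now shows that $X'$ is a Fano manifold of index $c+3>\dim X'+1$, which is impossible. ⋄
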